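\documentclass[10pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[mathscr]{euscript}
\usepackage{fullpage}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{thmint}{Theorem}
\renewcommand{\thethmint}{\Alph{thmint}}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\sG}{\mathsf{G}}
\newcommand{\sH}{\mathsf{H}}
\newcommand{\sT}{\mathsf{T}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fs}{\mathfrak{s}}
\newcommand{\fz}{\mathfrak{z}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fv}{\mathfrak{v}}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Rm}{Rm}
\DeclareMathOperator{\scal}{scal}
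\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\grad}{grad}

\title[]{On the asymptotic geometry of cohomogeneity one \\ Ricci-flat manifolds and steady Ricci solitons}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine the geometry at infinity of all complete Ricci-flat manifolds and steady gradient Ricci solitons on which a compact Lie group acts with cohomogeneity one. Unless it is flat, the metric is asymptotic to a bundle with flat fibers of constant size over a cone, respectively a paraboloid, with locally homogeneous Einstein cross-section. In the Ricci-flat case it follows that the tangent cone at infinity is unique and that the order of volume growth is an integer.
\end{abstract}

\maketitle

\section{Introduction}

A steady gradient Ricci soliton is a Riemannian manifold $(M,g)$ with a function $f$ such that $\Ric(g)+\mathrm{Hess}_g(f)=0$. Ricci-flat manifolds are the case of constant $f$. Complete examples model the degenerations of Einstein metrics and the singularities of the Ricci flow, and the first step in classifying them is to understand their geometry at infinity. \smallskip

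For Ricci-flat manifolds with {\it Euclidean volume growth} there is a general theory. Every tangent cone at infinity is a metric cone \cite{CC96}, and it is unique if one of them has a smooth cross-section \cite{CT94,CM14}. In the {\it collapsed} case this picture breaks down: the order of volume growth need not be an integer \cite{Hat11}, and the tangent cone need not be unique \cite{Hat17}. \smallskip

Many of the known examples have {\it cohomogeneity one}, that is, a compact Lie group acts on them isometrically with hypersurface orbits. Besides asymptotically conical metrics (see, e.g., \cite{Boe99}), they include metrics asymptotic to a circle bundle over a cone. Such are the Taub--NUT and Atiyah--Hitchin metrics \cite{AH88} and their analogues with holonomy $\mathsf{G}_2$, $\mathsf{Spin}(7)$ or generic holonomy \cite{CGLP02,FHN21,Chi21}. For steady solitons, paraboloids take the place of cones \cite{BDW15,App17,Win23}. In these works the asymptotics come from explicit formulas, or from an analysis of the ODE for a particular class of principal orbits. To our knowledge it has remained open whether other behaviors occur, such as fractional volume growth or oscillation between several cones. We show that they do not.

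\begin{thmint}\label{thm:A}
Let $(M,g)$ be a complete, non-flat Ricci-flat manifold or steady gradient Ricci soliton, on which a compact connected Lie group $\sG$ acts isometrically with cohomogeneity one and principal orbit $\sG/\sH$. Set $r(t)\coloneqq t$ if $g$ is Ricci-flat, and $r(t)\coloneqq\sqrt t$ otherwise. Then $g$ is asymptotic to a $\sG$-invariant metric
$$
g_\infty=\mathrm{d}t^2+r(t)^2\,\check g+\hat g \quad\text{on } (0,\infty)\times\sG/\sH \,,
$$
where $\hat g$ is a flat metric along an abelian subalgebra $\fa$ of the centralizer of $\fh$, and $\check g$ is an Einstein metric with positive Einstein constant on the local quotient of $\sG/\sH$ by $\fa$.
\end{thmint}

Here $t$ is the distance from the singular orbit, and {\it asymptotic} means that $r^k|(D^{g_\infty})^k(g-g_\infty)|_{g_\infty}\to0$ as $t\to\infty$, for all $k\geq0$. The algebra $\fa$ acts locally on $\sG/\sH$ from the right. It may be zero, and the quotient is a point only if $\sG/\sH$ is a torus. Nothing is assumed about the curvature, the volume growth, the holonomy or the isotropy representation. See Theorem \ref{thm:last} for a more detailed statement. \smallskip

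Our starting point is the method by which Krishnan and Pediconi \cite{KP26} study ancient homogeneous Ricci flows. Their idea is that a compact homogeneous space with bounded curvature and diameter can collapse only along a torus in the normalizer of the isotropy group. One averages the metric over this torus, in the spirit of \cite{CFG92}, and passes to the quotient. Since the Lie bracket is fixed while the fibers shrink, the O'Neill tensor is expected to disappear.

We need this principle in a different form, because the splitting in \cite[Theorem B(ii)]{KP26} requires further hypotheses (see Remark \ref{rem:irr}). What holds in general is that covectors in the collapsed directions are almost closed, which gives a one-sided bound on their Ricci curvature. Fix an $\Ad(\sG)$-invariant inner product $Q$ on $\fg$, and set $\fm\coloneqq\fh^\perp$ and $\fs\coloneqq[\fg,\fg]$. For $\omega\in\fm^*\subset\fg^*$, let $|\omega|_\fs$ be the $Q$-norm of $\omega|_\fs$.

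\begin{thmint}\label{thm:B}
Let $\sG/\sH$ be a compact homogeneous space with $\fs\not\subset\fh$. Let $\mathscr{M}(K,D)$ be the set of $\sG$-invariant metrics $\gamma$ on it with $|\Ric(\gamma)|_\gamma\leq K$ and $\diam(\gamma)\leq D$.
\begin{itemize}
\item[i)] There is $C>0$ such that every $\gamma\in\mathscr{M}(K,D)$ satisfies $|X|_\gamma\leq C|X|_Q$ on $\fs$, and $|X|_\gamma\geq C^{-1}|X|_Q$ on some two-plane in $\fs$.
\item[ii)] For every $\delta>0$ there is $\epsilon>0$ such that, for all $\gamma\in\mathscr{M}(K,D)$ and $\omega\in\fm^*$,
$$
|\omega|_\fs\leq\epsilon|\omega|_\gamma\quad\Longrightarrow\quad\Ric(\gamma)(\omega^\sharp,\omega^\sharp)\leq\delta|\omega|_\gamma^2 \,.
$$
\item[iii)] If a sequence in $\mathscr{M}(K,D)$ tends to zero on a fixed subspace $\fa\subset\fm$, then $[\fh+\fa,\fa]=0$.
\end{itemize}
\end{thmint}

To prove Theorem \ref{thm:A}, we first show that the orbits, rescaled by $r(t)^{-2}$, lie in some $\mathscr{M}(K,D)$. By Theorem \ref{thm:B}(ii) and the soliton equation, a direction that is sufficiently collapsed at one time keeps collapsing at a definite rate. This singles out a fixed abelian subalgebra $\fa$. Next we prove that the corresponding distribution has uniformly bounded derivatives. It follows that $g$ is invariant under the torus generated by $\fa$, up to an error that decays faster than any power of $t$. After averaging, a maximum principle shows that the O'Neill tensor decays. The metric on the quotient then solves a perturbed gradient-like system, and it converges by the {\L}ojasiewicz inequality. \smallskip

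We list some consequences. In the Ricci-flat case, the tangent cone at infinity is a unique metric cone, and the volume of balls is asymptotic to a multiple of an integer power of the radius (Corollary \ref{cor:cone}). If the normalizer of $\fh$ is $\fh$ itself, for example if $\sG$ and $\sH$ have equal rank, then $\fa=0$. In that case the metric is asymptotically conical or paraboloidal, and it can exist only if $\sG/\sH$ carries an invariant Einstein metric. If $N_{\sG}(\sH_0)/\sH_0$ has rank one, as for the Aloff--Wallach spaces, the only other possibility is a circle bundle with fibers of constant length.

Two features of the result cannot be improved. The torus symmetry is in general only asymptotic, as the Atiyah--Hitchin metric shows. Also, $\fa$ need not generate a closed subgroup. The model for this is the quotient of $\mathbb{R}\times\mathbb{C}^n$ by a translation composed with an irrational Hopf rotation, which occurs as the end of Euclidean Myers--Perry metrics with equal rotation parameters. We do not treat non-compact groups, and we do not claim a polynomial rate of convergence to $\check g$. \medskip

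Section \ref{sect:prel} contains notation and the basic equations. Theorem \ref{thm:B} is proved in Section \ref{sect:precpt}. In Section \ref{sect:collapse} we construct $\fa$ and symmetrize the metric, and in Section \ref{sect:conv} we prove Theorem \ref{thm:A}. The curvature and diameter estimates are proved in Appendix \ref{app:est}, and a convergence lemma for gradient-like systems in Appendix \ref{app:loj}.

\section{Preliminaries}\label{sect:prel}

We write $D^g$ for the Levi-Civita connection of $g$, and $\Ric$ for both the Ricci tensor and the Ricci endomorphism. The letters $C,c$ denote positive constants that do not depend on $t$ or on the index of a sequence. A quantity is $O(t^{-\infty})$ if it is $O(t^{-k})$ for every $k$.

\subsection{Compact homogeneous spaces}\label{sub:hom}

Let $\sG$ be compact and connected, with $\fg=\fs\oplus\fz$ where $\fz$ is the center, and let $m\coloneqq\dim\sG/\sH$. Invariant metrics are $\Ad(\sH)$-invariant inner products on $\fm$. We also view them as semidefinite forms on $\fg$ with kernel $\fh$. When convenient we work on the finite cover $\sG/\sH_0$, which changes diameters by a bounded factor. Each element $X$ of the subalgebra $\fm_0\coloneqq\{X\in\fm:[\fh,X]=0\}$ defines an invariant vector field $X^R$ on $\sG/\sH_0$, whose flow consists of right translations.

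Let $\gamma$ be an invariant metric, and let $e_1,\dots,e_m$ be a $Q$-orthonormal eigenbasis with eigenvalues $x_1\leq\dots\leq x_m$. Put $c_{ijk}\coloneqq Q([e_i,e_j],e_k)^2$ and $c_i\coloneqq\sum_\alpha|[z_\alpha,e_i]|_Q^2$, where $\{z_\alpha\}$ is a $Q$-orthonormal basis of $\fh$. The Killing form takes the value $-2c_i-\sum_{j,k}c_{ijk}$ on $e_i$, so \cite[7.38]{Bes87} gives
\begin{equation}\label{eq:ric}
\rho_i\coloneqq\frac{\Ric(\gamma)(e_i,e_i)}{x_i}=\frac{c_i}{x_i}+\frac14\sum_{j,k}c_{ijk}\,\frac{x_i^2-(x_j-x_k)^2}{x_ix_jx_k}\,.
\end{equation}

An $\Ad(\sH_0)$-invariant $\omega\in\fm^*$ defines an invariant one-form, with $\mathrm{d}\omega(X,Y)=-\omega([X,Y])$. Its length is constant, and its divergence is constant and hence zero. By the Bochner formula,
\begin{equation}\label{eq:bochner}
\Ric(\gamma)(\omega^\sharp,\omega^\sharp)\leq|\mathrm{d}\omega|_\gamma^2\,.
\end{equation}

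Let $\fa\subset\fm_0$ be an abelian subalgebra and let $\sT$ be the closure of $\exp(\fa)$. If $\gamma$ is also $\Ad(\sT)$-invariant, the fields $X^R$ with $X\in\fa$ are commuting Killing fields of constant length. Locally they define a Riemannian submersion with totally geodesic flat fibers. Its base is a locally homogeneous space $(B,\check\gamma)$ with tangent space $\fm/\fa$, which we call the {\it local quotient}. Let $F$ be the $\fa$-valued curvature form. By \cite[9.36]{Bes87},
\begin{equation}\label{eq:oneill}
\Ric(\gamma)(X,X)=\tfrac14|\gamma(F,X)|^2_\gamma\ \text{ for } X\in\fa\,,\qquad
\big|\Ric(\gamma)|_{\fa^\perp\times\fa^\perp}-\Ric(\check\gamma)\big|_\gamma\leq C|F|_\gamma^2\,.
\end{equation}
The curvature of $B$ is given by the usual algebraic formulas for the pair $(\fg,\fh+\fa)$, whether or not $\exp(\fa)$ is closed. In particular, $\scal$ is an analytic function on the space of $\Ad(\sH_0\sT)$-invariant inner products $x$ on $\fm/\fa$. Since $\fg$ is unimodular, its gradient for the metric $|\dot x|^2=\tr\big((x^{-1}\dot x)^2\big)$ is $-\Ric(x)$.

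\subsection{Steady solitons of cohomogeneity one}\label{sub:coh1}

Let $(M^{m+1},g,f)$ be as in Theorem \ref{thm:A}. After averaging, $f$ is $\sG$-invariant. In the {\it Ricci-flat case} we take $f=0$. Otherwise we speak of the {\it soliton case}. There $\scal(g)>0$ by \cite{Che09} and the strong maximum principle, and we scale $g$ so that the constant $\scal(g)+|\mathrm{d}f|^2$ equals $1$.

A compact steady soliton is Ricci-flat. A complete one with two ends is the product of a line and a compact Ricci-flat manifold \cite{MW11}. In cohomogeneity one, both are flat by Bochner's theorem. Hence $M/\sG=[0,\infty)$, and $g=\mathrm{d}t^2+g_t$ on $(0,\infty)\times\sG/\sH$. Set
$$
L\coloneqq\tfrac12g_t^{-1}g_t'\,,\quad h\coloneqq\tr L\,,\quad w\coloneqq e^{-f}\sqrt{\det g_t}\,,\quad\xi\coloneqq w'/w=h-f'\,,\quad\Delta u\coloneqq w^{-1}(wu')'\,.
$$
The soliton equation gives (see \cite{EW00,BDW15})
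\begin{equation}\label{eq:ode}
(wL)'=w\Ric(g_t)\,,\qquad\xi'=-|L|^2\,.
\end{equation}

The next facts are known (cf.\ \cite{BDW15}), and we recall the argument. In the soliton case $\Delta f=-1$ and $\Delta\scal(g)=-2|\Ric(g)|^2$. Integrating from the singular orbit gives $f'<0$ and $\scal(g)'\leq0$, hence $f''\leq0$. So in both cases $h'=f''-|L|^2\leq-h^2/m$ on $(0,\infty)$. This forces
\begin{equation}\label{eq:h}
0\leq h(t)=\int_t^\infty\big(|L|^2+|f''|\big)\leq\frac mt\,.
\end{equation}
In the soliton case, $\Delta f=-1$ now gives $f'\to-1$, and so $1\leq\xi\leq1+m/t$. In both cases $0\leq\xi\leq Ct/r^2$ for $t\geq1$. The following estimates are proved in Appendix \ref{app:est}.

\begin{proposition}\label{prop:apriori}
For $t\geq1$ and $k\geq0$,
$$
|\Rm(g)|\leq Cr^{-2}\,,\quad|(D^g)^kL|\leq C_k\,t^{-1}r^{-k}\,,\quad|L'|\leq Ct^{-2}\,,\quad\diam(g_t)\leq Cr\,.
$$
\end{proposition}

Set $\gamma_t\coloneqq r^{-2}g_t$. By Proposition \ref{prop:apriori} and \eqref{eq:ode}, there are $K,D>0$ such that for $t\geq2$
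\begin{equation}\label{eq:bounds}
\gamma_t\in\mathscr{M}(K,D)\,,\qquad|(D^{\gamma_t})^k(tL)|_{\gamma_t}\leq C_k\,,\qquad t^{-C}Q\leq g_t\leq t^CQ\,.
\end{equation}

\begin{lemma}\label{lem:proj}
Let $E\subset\fm$ be a fixed subspace, let $P$ be the $g_t$-orthogonal projection onto $E$, and put $L_E\coloneqq(1-P)LP$. Then
$$
P'=2PL(1-P)\,,\qquad\Delta\log\det(g_t|_E)=2\tr\big(P\Ric(g_t)\big)+4|L_E|^2\,.
$$
Moreover, $\Delta\log|\omega|_{g_t}\geq-\Ric(g_t)(\omega^\sharp,\omega^\sharp)/|\omega|^2_{g_t}$ for every non-zero $\omega\in\fm^*$.
\end{lemma}

\begin{proof}
The first formula is the derivative of $g_t(PU,X)=g_t(U,X)$ for $X\in E$. The second follows from it, from \eqref{eq:ode} and from $(\log\det g_t|_E)'=2\tr(PL)$. For the last claim take $E=\ker\omega$, and note that $|\omega|^2_{g_t}$ is a constant multiple of $\det(g_t|_E)/\det g_t$.
\end{proof}

\begin{remark}\label{rem:torus}
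Suppose that $\fs\subset\fh$. Then the orbits are flat tori and $wL$ is constant. In the soliton case $L$ decays exponentially, so Theorem \ref{thm:A} holds with $\fa=\fm$. In the Ricci-flat case $w$ is affine. Smoothness at $t=0$ then forces $tL$ to be zero or a constant projection of rank one, so $g$ is flat. We therefore assume from now on that $\fs\not\subset\fh$.
\end{remark}

\section{Precompactness of invariant metrics}\label{sect:precpt}

In this section we prove Theorem \ref{thm:B}. The first lemma is close to the estimates for divergent sequences of invariant metrics in \cite{BWZ04,Ped19}. We keep the notation of \eqref{eq:ric}.

\begin{lemma}\label{lem:alg}
Suppose that $|\Ric(\gamma)|_\gamma\leq K$. Then, with $C=C(m)$,
$$
c_i\leq CKx_i\,,\qquad c_{ijk}\leq CK\max\{x_i,x_j\}\,,\qquad c_{ijk}\leq CK\,\frac{x_ix_j}{x_k}\ \text{ if } x_k\geq2\max\{x_i,x_j\}\,.
$$
\end{lemma}

\begin{proof}
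For $i<j<k$ put
$$
E_{ijk}\coloneqq c_{ijk}\Big(\frac{(x_k-x_j)^2}{x_ix_jx_k}+\frac1{x_k}\Big)\,.
$$
If $x_k\geq2x_j$, then $E_{ijk}\geq c_{ijk}x_k/(4x_ix_j)$. In all cases $E_{ijk}\geq c_{ijk}/(2x_j)$. It therefore suffices to bound $c_k/x_k$ and $E_{ijk}$ by $CK$.

Call $p$ a {\it cut} if $p=m$ or $x_{p+1}\geq2x_p$. We use downward induction on the cuts. Let $p$ be a cut, and suppose the bounds hold for all $k>p$. A triple $i<j<k$ with $k>p$ contributes at least $-E_{ijk}/2$ to $\rho_i$. If $j\leq p$, it contributes at least $-2E_{ijk}$ to $\rho_j$.

For $0<x\leq y\leq z$ we have
$$
\sum_{\rm cyc}x\big(x^2-(y-z)^2\big)=\sum_{\rm cyc}x(x-y)(x-z)+3xyz\geq z(z-y)^2+3xyz\,.
$$
So a triple with $k\leq p$ contributes at least $x_kE_{ijk}/2$ to $\sum_{l\leq p}x_l\rho_l$. Altogether,
$$
\sum_{k\leq p}c_k+\frac12\sum_{i<j<k\leq p}x_kE_{ijk}\leq\sum_{l\leq p}x_l\rho_l+CKx_p\leq CKx_p\,.
$$
If $k\leq p$ and there is no cut in $[k,p)$, then $x_p\leq2^mx_k$. This gives the bounds for such $k$ and completes the induction.
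\end{proof}

Consider now a sequence of invariant metrics with $|\Ric|\leq K$. We omit its index from the notation. After passing to a subsequence, each $e_i$ converges and each $x_i$ converges in $[0,\infty]$. We call $i$ {\it small}, {\it medium} or {\it large} according as this limit is zero, positive and finite, or infinite. Let $\fv$ be the span of the $e_a$ with $a$ small, and let $\fv_\infty$ be its limit.

\begin{lemma}\label{lem:comm}
Eventually $\fv\subset\fm_0$, and $|[e_a,e_b]|_Q\leq C\sqrt{x_ax_b}$ for all small $a,b$. In particular, $\fv_\infty$ is an abelian subalgebra of $\fm_0$.
\end{lemma}

\begin{proof}
Eventually $\fv$ is a sum of eigenspaces, so it is $\Ad(\sH)$-invariant. The trace of the Casimir operator of $\fh$ on $\fv$ is $\sum_ac_a$, which tends to zero by Lemma \ref{lem:alg}. This operator has a fixed finite non-negative spectrum on $\fm$. Hence it eventually vanishes on $\fv$, that is, $\fv\subset\fm_0$.

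Fix a small index $l$. Let $u$ be the conjugate of $\lim e_l$ that lies in the same closed Weyl chamber as $e_l$. Then $[u,e_l]=0$ and $u-e_l\to0$. Write $A_\perp$ for the component of $A\in\fg$ orthogonal to the centralizer of $u$. The roots that do not vanish on $u$ stay bounded away from zero on $e_l$, so $|A_\perp|_Q\leq C|[A,e_l]|_Q$. Since $Q([A,A'],u)=Q([A_\perp,A'_\perp],u)$, we get
$$
|Q([A,A'],e_l)|\leq o(1)\,|[A,A']|_Q+C\,|[A,e_l]|_Q\,|[A',e_l]|_Q\quad\text{for all }A,A'\in\fg\,.
$$
For small $a$ put $\nu_a\coloneqq\max\{|[e_a,e_l]|_Q:l\text{ small}\}$. By Lemma \ref{lem:alg}, $\nu_a\to0$. We estimate the small components of $[e_a,e_b]\in\fm_0$ by the last inequality, and the others by Lemma \ref{lem:alg}. After absorbing the $o(1)$ term, this yields
$$
|[e_a,e_b]|_Q\leq C\sqrt{x_ax_b}+C\nu_a\nu_b\,.
$$
Taking the maximum over $b$ gives $\nu_a\leq C\sqrt{x_a}$. Substituting this back proves the lemma.
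\end{proof}

\begin{proposition}\label{prop:upper}
If $\sG$ is semisimple and the diameters along the sequence are bounded, then there are no large indices.
\end{proposition}

\begin{proof}
We may assume that $\sH$ is connected. Suppose that some index is large. Let $P$ be the $Q$-orthogonal projection of $\fg$ onto the span of $\fh$ and of the small and medium $e_j$. Consider the equivariant map $a\sH\mapsto\Ad(a)P\Ad(a)^{-1}$. Its derivative along the unit vector $e_i/\sqrt{x_i}$ is $[\ad(e_i),P]/\sqrt{x_i}$. This tends to zero if $i$ is large. If $i$ is not large, then $[\fh,e_i]$ lies in the image of $P$, and by Lemma \ref{lem:alg} the squared norm of the derivative is
$$
2\sum_{j\text{ not large}}\ \sum_{k\text{ large}}\frac{c_{ijk}}{x_i}\leq C\sum_{j\text{ not large}}\ \sum_{k\text{ large}}\frac{x_j}{x_k}\longrightarrow0\,.
$$
By the diameter bound, $\lim P$ commutes with $\Ad(\sG)$. Its kernel is therefore a non-zero ideal $\mathfrak{j}$, and $[\fh,\mathfrak{j}]=0$.

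Let $Y_i$ be the $\mathfrak{j}$-component of $e_i/\sqrt{x_i}$. Then $Y_i\to0$ if $i$ is medium or large. If $a,b$ are small, then $[e_a,e_b]/\sqrt{x_ax_b}$ is bounded by Lemma \ref{lem:comm}, and its large components tend to zero by Lemma \ref{lem:alg}. Hence $[Y_a,Y_b]\to0$.

We now choose unit vectors $Y\in\mathfrak{j}$ with $[Y_i,Y]\to0$ for all $i$. If all $Y_a$ tend to zero, any fixed $Y$ will do. Otherwise, pass to a subsequence on which some $|Y_a|_Q$ is bounded below, and take $Y=Y_a/|Y_a|_Q$. The derivative of the map $a\sH\mapsto\Ad(a)Y$ then tends to zero, and so does its oscillation. But this map has norm one, and it has mean zero because $\fg$ is semisimple. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:B}]
It suffices to prove each claim along a subsequence of an arbitrary sequence in $\mathscr{M}(K,D)$. Let $\bar\fh$ be the projection of $\fh$ to $\fs$. Dividing $\sG/\sH$ by the connected center of $\sG$ gives a homogeneous space with Lie algebra pair $(\fs,\bar\fh)$ and a quotient metric $\bar\gamma$. By \eqref{eq:oneill}, the curvature form $F$ of this submersion is bounded, and hence so is $\Ric(\bar\gamma)$. Also $\diam(\bar\gamma)\leq D$. From here on, $e_i$, $x_i$ and $\fv$ refer to $\bar\gamma$. By Proposition \ref{prop:upper}, every index is small or medium. \smallskip

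\noindent{\it Claim i).} For $Y,Y'\in\fs$, the vertical component of $[Y,Y']$ at the origin is $\pm F(Y,Y')$. Its length is at most $C|Y|_{\bar\gamma}|Y'|_{\bar\gamma}$. Since $\bar\gamma\leq CQ$ and $\fs=[\fs,\fs]$, we obtain $\gamma\leq CQ$ on $\fs$.

By Lemma \ref{lem:comm}, $\bar\fh+\fv_\infty$ is a subalgebra of $\fs$ whose derived algebra is $[\bar\fh,\bar\fh]=[\fh,\fh]\neq\fs$. So it is a proper subalgebra, and since $\fs$ is compact semisimple its codimension is at least two. Hence at least two indices are medium. As $\gamma\geq\bar\gamma$, the lower bound follows. \smallskip

\noindent{\it Claim ii).} Suppose that $|\omega|_\gamma=1$ and $|\omega|_\fs\to0$. We must show that $\limsup\Ric(\gamma)(\omega^\sharp,\omega^\sharp)\leq0$. Consider the covector that agrees with $\omega$ on the medium $e_i$ and vanishes on $\fz+\bar\fh+\fv$. Its $\gamma$-norm and its $Q$-norm tend to zero. Since $\Ric(\gamma)$ is bounded, we may subtract it from $\omega$. Then $\omega|_\fs=Q(U,\cdot\,)$ with $U\in\bar\fh+\fv$ and $U\to0$.

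As $\omega$ vanishes on $[\bar\fh,\bar\fh]\subset\fh$, we have $[U,\bar\fh]=0$. So $\omega$ is $\Ad(\sH_0)$-invariant. The form $\mathrm{d}\omega$ descends to the quotient, and
$$
|\mathrm{d}\omega|^2_\gamma=\sum_{i,j}\frac{Q(U,[e_i,e_j])^2}{x_ix_j}\,.
$$
Each term is at most $C|U|_Q^2$. This is clear if both indices are medium, and it follows from Lemma \ref{lem:comm} if both are small. If only $i$ is small, then $[\bar\fh,e_i]=0$, and Lemma \ref{lem:comm} gives $|[U,e_i]|_Q\leq C|U|_Q\sqrt{x_i}$. Thus $|\mathrm{d}\omega|_\gamma\to0$, and \eqref{eq:bochner} proves the claim. \smallskip

\noindent{\it Claim iii).} The subspace $\fa$ lies in the subalgebra $\mathfrak{k}\coloneqq\fz+\bar\fh+\fv_\infty$, which satisfies $[\mathfrak{k},\mathfrak{k}]\subset\fh\subset\mathfrak{k}$. Since $\fa$ is $Q$-orthogonal to $[\mathfrak{k},\mathfrak{k}]$, it is central in $\mathfrak{k}$.
\end{proof}

\begin{remark}\label{rem:irr}
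Shrink a bi-invariant metric on $S^3\times S^3$ along an irrational line in the maximal torus. The diameter, the curvature and all its derivatives stay bounded, and the Gromov--Hausdorff limit is $S^2\times S^2$. The local limit, however, is the product of a line and a five-dimensional space of positive Ricci curvature. So the local limit need not be the product of the Gromov--Hausdorff limit and a flat factor. For this reason we work with subalgebras instead of closed tori, and we derive the splitting from the soliton equation.
\end{remark}

\section{Geometry of the collapsing orbits}\label{sect:collapse}

We return to the setting of Section \ref{sub:coh1}.

\subsection{The collapsing directions}

\begin{lemma}\label{lem:w}
For $2\leq t\leq\tau$ and $0\leq\kappa\leq\frac12$,
$$
\frac{w(\tau)}{w(t)}\geq c\Big(\frac\tau t\Big)^2\,,\qquad\int_2^tw(s)\,r(s)^{-2}s^{-\kappa}\,\mathrm{d}s\leq C\,w(t)\,t^{-1-\kappa}\,.
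$$
\end{lemma}

\begin{proof}
In the soliton case, both inequalities follow from $\xi\geq1$. In the Ricci-flat case, the second follows from the first. By Theorem \ref{thm:B}(i), some two-plane in $\fm$ has its area multiplied by at least $c(\tau/t)^2$ between the times $t$ and $\tau$. The logarithmic derivative of this area at time $s$ is at most $\sqrt2|L|\leq s^{-1}+\frac s2|L|^2$. Hence $\int_t^\tau s|L|^2\,\mathrm{d}s\geq2\log(\tau/t)-C$. On the other hand, by \eqref{eq:ode} and \eqref{eq:h},
$$
\int_t^\tau s|L|^2\,\mathrm{d}s=-\int_t^\tau sh'\,\mathrm{d}s\leq m+\log\frac{w(\tau)}{w(t)}\,.\qedhere
$$
\end{proof}

\begin{lemma}\label{lem:cone}
There are $\epsilon,t_0>0$ with the following property. If $t\geq t_0$ and $|\omega|_\fs<\epsilon|\omega|_{\gamma_t}$, then
$$
|\omega|_{\gamma_\tau}\geq\big(r(\tau)/r(t)\big)^{1/2}|\omega|_{\gamma_t}\quad\text{for all }\tau\geq t\,.
$$
\end{lemma}

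\begin{proof}
Let $\Lambda>1$ and $\delta>0$. On $[t/\Lambda,t]$, the norm $|\omega|_{\gamma_s}$ changes by a factor of at most $\Lambda^C$. If $\epsilon$ is small in terms of $\Lambda$ and $\delta$, then Theorem \ref{thm:B}(ii) and Lemma \ref{lem:proj} give $\Delta\log|\omega|_{g_s}\geq-\delta r^{-2}$ on this interval. We integrate, using $|L|\leq C/s$ at the left endpoint and Lemma \ref{lem:w}. For $t\geq2\Lambda$ this gives
$$
w(t)\,(\log|\omega|_{g_t})'\geq-C\,\frac{\Lambda\,w(t/\Lambda)}t-C\delta\,\frac{w(t)}t\geq-C\big(\Lambda^{-1}+\delta\big)\frac{w(t)}t\,.
$$
Choose $\Lambda$ and $\delta$ so that $C(\Lambda^{-1}+\delta)\leq\frac14$. Since $|\omega|_{\gamma_t}=r|\omega|_{g_t}$ and $r'/r\geq1/(2t)$, we get $(\log|\omega|_{\gamma_t})'\geq r'/(2r)$. In particular the hypothesis persists at all later times, and the lemma follows.
\end{proof}

Let $\fa\subset\fm$ be the annihilator of the subspace
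$$
\mathcal{E}\coloneqq\big\{\omega\in\fm^*:|\omega|_{\gamma_t}\text{ is bounded as }t\to\infty\big\}\,.
$$
Let $\fs_\fm$ be the projection of $\fs$ to $\fm$, and let $\fb$ be the $Q$-orthogonal complement of $\fa\cap\fs_\fm$ in $\fs_\fm$. Both $\fa$ and $\fb$ are $\Ad(\sH)$-invariant.

\begin{proposition}\label{prop:split}
The space $\fa$ is an abelian subalgebra of $\fm_0$, $\fm=\fa\oplus\fb$, and $d\coloneqq\dim\fb\geq2$. For large $t$ and all $\tau\geq t$, the following hold.
\begin{itemize}
\item[i)] The restriction of $\gamma_t$ to $\fb$ and its quotient on $\fm/\fa\cong\fb$ are uniformly equivalent to $Q$.
\item[ii)] $|X|_{\gamma_\tau}\leq C\big(r(t)/r(\tau)\big)^{1/2}|X|_{\gamma_t}$ for all $X\in\fa$.
\item[iii)] $\gamma_\tau\leq C\gamma_t$.
\end{itemize}
\end{proposition}

\begin{proof}
By Theorem \ref{thm:B}(i), $|\omega|_\fs\leq C|\omega|_{\gamma_t}$ for all $\omega$. For $t\geq t_0$, consider the open cones $\{\omega:|\omega|_\fs<\epsilon|\omega|_{\gamma_t}\}$. By Lemma \ref{lem:cone} they increase with $t$, and their union is the complement of $\mathcal{E}$. So on $\mathcal{E}$ the norms $|\cdot|_{\gamma_t}$ are uniformly equivalent to $|\cdot|_\fs$. In particular, restriction to $\fs$ is injective on $\mathcal{E}$, which means that $\fm=\fa\oplus\fb$. Since $\mathcal{E}$ is dual to $\fm/\fa$, the quotient metric is uniformly equivalent to $Q$. It is at most $\gamma_t|_\fb\leq CQ$, which proves i).

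By i), the projections of $\fm=\fa\oplus\fb$ onto its two summands are uniformly bounded with respect to $\gamma_t$. Hence $\gamma_t|_\fa$ is uniformly equivalent to the dual of the metric that $\gamma_t$ induces on the annihilator $\mathcal{F}$ of $\fb$. We have $\mathcal{F}\cap\mathcal{E}=0$, so by compactness one of the cones above contains $\mathcal{F}\setminus\{0\}$. Lemma \ref{lem:cone} now gives ii), and iii) follows from i) and ii).

By ii), $\gamma_t\to0$ on $\fa$. So $[\fh+\fa,\fa]=0$ by Theorem \ref{thm:B}(iii), and $d\geq2$ by Theorem \ref{thm:B}(i).
\end{proof}

\subsection{Symmetrization}

Let $\sT$ be the closure of $\exp(\fa)$. It is normalized by $\sH$ and it preserves $\fb$. Let $\Pi=\Pi_t$ be the $g_t$-orthogonal projection onto $\fa$, regarded as an invariant tensor field. The next lemma is an instance of the smoothness of invariant bundles under domination (cf.\ \cite{HPS77}).

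\begin{lemma}\label{lem:smooth}
For large $t$, $|(D^{\gamma_t})^k\Pi_t|_{\gamma_t}\leq C_k$ for all $k$.
\end{lemma}

\begin{proof}
Fix $t$ and set $\tau=e^\sigma t$ with $\sigma\geq0$. Let $S_0$ be the differential of the identity map from $(\sG/\sH,\gamma_t)$ to $(\sG/\sH,\gamma_\tau)$. Let $S_k\coloneqq\nabla^kS_0$, where $\nabla$ is induced by the Levi-Civita connections of the source and the target. By \eqref{eq:bounds}, the tensor $\Theta\coloneqq\partial_\sigma D^{\gamma_\tau}$ and all its derivatives are bounded with respect to $\gamma_\tau$. We have
$$
\partial_\sigma S_0=0\,,\qquad\partial_\sigma S_{k+1}=\nabla(\partial_\sigma S_k)+\Theta(S_0,S_k)\,.
$$
By induction, $\partial_\sigma S_k$ is a sum of derivatives of $\Theta$ evaluated on tensors $S_i$ with $i<k$. By Proposition \ref{prop:split}(iii), the target norm of a fixed vector increases by at most a constant factor as $\sigma$ increases. Integrating in $\sigma$, we find inductively that each $|S_k|$ is bounded by a polynomial in $\sigma$, uniformly in $t$.

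Write $\gamma_\tau=\gamma_t(A_\sigma\,\cdot\,,\cdot\,)$. Since $\gamma_\tau=\gamma_\tau(S_0\,\cdot\,,S_0\,\cdot\,)$, every $\mathcal{C}^k(\gamma_t)$-norm of $A_\sigma$ is bounded by a polynomial in $\sigma$. By Proposition \ref{prop:split} and the min-max principle, $A_\sigma$ has $\dim\fa$ eigenvalues below $Ce^{-\sigma/2}$, and its other eigenvalues lie in $[c,C]$. For $\sigma$ larger than a fixed constant, let $P_\sigma$ be the spectral projection onto the first group of eigenvalues. By the Cauchy integral formula, its $\mathcal{C}^k$-norms are also polynomially bounded in $\sigma$.

For a $\gamma_t$-unit vector $X\in\fa$ we have $c|(1-P_\sigma)X|^2_{\gamma_t}\leq|X|^2_{\gamma_\tau}\leq Ce^{-\sigma/2}$. Hence $|P_\sigma-\Pi_t|_{\gamma_t}\leq Ce^{-\sigma/4}$. On any complete manifold, tensor fields satisfy $\|Du\|^2_{\mathcal{C}^0}\leq C\|u\|_{\mathcal{C}^0}\|D^2u\|_{\mathcal{C}^0}$. Applying this repeatedly shows that $P_{\sigma+1}-P_\sigma$ decays exponentially in every $\mathcal{C}^k$-norm, uniformly in $t$. Summing these differences proves the lemma.
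\end{proof}

Let $\hat g_t\coloneqq g_t|_\fa$, let $\check g_t$ be the quotient metric on $\fm/\fa\cong\fb$, and let $\theta_t\coloneqq\Pi_t|_\fb:\fb\to\fa$. Then
\begin{equation}\label{eq:dec}
|X+W|^2_{g_t}=|X+\theta_tW|^2_{\hat g_t}+|W|^2_{\check g_t}\quad\text{for }X\in\fa\,,\ W\in\fb\,.
\end{equation}
We measure $\theta_t$ using $\check g_t$ and $\hat g_t$. By Proposition \ref{prop:split},
\begin{equation}\label{eq:sizes}
cr^2Q\leq\check g_t\leq Cr^2Q\,,\qquad\hat g_t\leq CrQ\,,\qquad|\theta_t|\leq C\,.
\end{equation}
Let $g_t^\sT$ be the $\Ad(\sH\sT)$-invariant metric obtained from \eqref{eq:dec} by replacing $\theta_t$ and $\check g_t$ with their $\sT$-averages $\theta_t^\sT$ and $\check g_t^\sT$.

\begin{theorem}\label{thm:sym}
The differences $g_t-g_t^\sT$, $\check g_t-\check g_t^\sT$ and $\Ric(g_t)-\Ric(g_t^\sT)$ are $O(t^{-\infty})$, and so are all their derivatives with respect to $t$.
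\end{theorem}

\begin{proof}
We work on $(\sG/\sH_0,\gamma_t)$ and write $\gamma$, $D$ for the metric and its connection. Let $\mathcal{A}$ be the image of $\Pi$ and let $\mathcal{B}$ be the quotient of the tangent bundle by $\mathcal{A}$, identified with $\ker\Pi$. Both bundles carry the projected connections. For $X\in\fa$, the Lie derivative along $X^R$ acts on tensors built from $\mathcal{A}$ and $\mathcal{B}$. On invariant tensors it is the action of $\ad(X)$, up to sign.

On $\mathcal{A}$, this Lie derivative coincides with the projected covariant derivative. Indeed, the fields $Y^R$ with $Y\in\fa$ commute and have constant inner products, so both operators annihilate them. On $\mathcal{B}$, the two operators differ by the tensor $W\mapsto(1-\Pi)(D_W\Pi)X$. So the map sending a tensor $\mathcal{T}$ to $X\mapsto\ad(X)\cdot\mathcal{T}$ is a first-order differential operator. By Lemma \ref{lem:smooth}, its coefficients have uniformly bounded derivatives. Recall that $\ad(X)$ acts trivially on $\fa$. If an invariant tensor $\mathcal{T}$ has uniformly bounded derivatives of all orders, then iterating gives
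$$
|\ad(X)^k\cdot\mathcal{T}|_\gamma\leq C_k|X|_\gamma^k\leq C_k\,r^{-k/2}\quad\text{for each fixed }X\in\fa\,.
$$
The torus $\sT$ acts trivially on $\fa$, and the metric on $\fm/\fa$ is uniformly equivalent to the $\sT$-invariant metric $Q|_\fb$. Hence the decomposition of $\mathcal{T}$ into weight components is uniformly bounded. Choosing $X$ outside the kernels of the finitely many non-zero weights, we see that all components of $\mathcal{T}$ with non-zero weight are $O(t^{-\infty})$.

We apply this twice. Taking for $\mathcal{T}$ the metric of $\mathcal{B}$ gives $\check g_t-\check g_t^\sT=O(t^{-\infty})$. Next take the second fundamental form $\mathrm{II}$ of the leaves of $\mathcal{A}$, whose derivatives are bounded by Lemma \ref{lem:smooth}. Let $Y,Y'\in\fa$, and let $W\in\fb\otimes\mathbb{C}$ be a weight vector, with $[Y,W]=\mathrm{i}\alpha(Y)W$ and $\alpha\neq0$. By the Koszul formula,
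$$
2\,\mathrm{II}(Y,Y',W)=-\gamma([Y,W],Y')-\gamma([Y',W],Y)=-\mathrm{i}\big(\alpha(Y)\gamma(\theta_tW,Y')+\alpha(Y')\gamma(\theta_tW,Y)\big)\,.
$$
This symmetric form on $\fa$ has norm at least $c|\alpha|_\gamma|\theta_tW|_\gamma$, and $|\alpha|_\gamma\geq c$. Therefore $\theta_t-\theta_t^\sT=O(t^{-\infty})$.

By \eqref{eq:bounds} and \eqref{eq:ode}, the matrices $g_t$, $g_t^{-1}$ and all their $t$-derivatives are polynomially bounded in $t$. The Ricci tensor is a polynomial in the metric and its inverse. This proves the claim for the three differences, and the claim for their derivatives follows by interpolation.
\end{proof}

\section{Convergence to a cone or a paraboloid}\label{sect:conv}

We now prove the following statement. Together with Remark \ref{rem:torus}, it implies Theorem \ref{thm:A}.

\begin{theorem}\label{thm:last}
In the setting of Section \ref{sect:collapse}, $\hat g_t$ converges to an inner product $\hat g$ on $\fa$, and $r^{-2}\check g_t$ converges to an $\Ad(\sH\sT)$-invariant inner product $\check g$ on $\fb$. On the local quotient,
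$$
\Ric(\check g)=(d-1)\,\check g\ \text{ in the Ricci-flat case}\,,\qquad\Ric(\check g)=\tfrac12\,\check g\ \text{ in the soliton case}\,.
$$
Moreover, $g$ is asymptotic to $g_\infty=\mathrm{d}t^2+r^2\check g+\hat g$.
\end{theorem}

\begin{proof}
Throughout, $t$ is large and $\kappa\in(0,\frac12]$ is a constant that may decrease from line to line. \smallskip

\noindent{\it Step 1: Decay of the O'Neill tensor.}
Using a basis adapted to $\fm=\fa\oplus\fb$, define
$$
\varphi\coloneqq\log\det(g_t|_\fa)+\log\det(g_t|_\fb)-\log\det g_t=\log\det(1+\theta_t^*\theta_t)\,.
$$
By \eqref{eq:sizes}, $\varphi$ is bounded and comparable to $|\theta_t|^2$. By Lemma \ref{lem:proj},
$$
\Delta\varphi\geq2\tr_\fa\Ric(g_t)-2\tr_{\fb^\perp}\Ric(g_t)+4|L_\fa|^2\,,
$$
where $\fb^\perp$ is the $g_t$-orthogonal complement of $\fb$.

Let $\omega$ be a $g_t$-unit covector that vanishes on $\fb$. It is $\Ad(\sH_0\sT)$-invariant, so $\mathrm{d}\omega$ descends to $\fm/\fa$. By \eqref{eq:sizes}, $|\omega|_Q\leq Cr^{1/2}$, and hence $|\mathrm{d}\omega|_{g_t}\leq Cr^{-3/2}$. By \eqref{eq:bochner}, $\tr_{\fb^\perp}\Ric(g_t)\leq Cr^{-3}$.

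Let $\eta:\fm\to\fa$ be the projection along $\fb$. The curvature form of $g_t^\sT$ is $F=\mathrm{d}\eta+\mathrm{d}\theta_t^\sT$. As above, $|\mathrm{d}\eta|\leq Cr^{-3/2}$. The operator $\mathrm{d}$ is injective on invariant one-forms that vanish on $\fa$, because a closed one vanishes on $\fs+\fh+\fa=\fg$. By \eqref{eq:sizes}, $|\mathrm{d}\theta_t^\sT|$ is therefore comparable to $|\theta_t^\sT|/r$. Now \eqref{eq:oneill} and Theorem \ref{thm:sym} give
\begin{equation}\label{eq:phi}
\Delta\varphi\geq c\,r^{-2}\varphi+4|L_\fa|^2-Cr^{-3}\,.
\end{equation}

Since $0\leq\xi\leq Ct/r^2$, we have $|\Delta t^{\pm\kappa}|\leq C\kappa\,t^{\pm\kappa}r^{-2}$. Take $\kappa$ so small that $C\kappa\leq c/2$, and take $A$ large. For every $\epsilon>0$, the function $\varphi-At^{-\kappa}-\epsilon t^\kappa$ is negative at the initial time and near infinity. By \eqref{eq:phi} it has no positive interior maximum. Letting $\epsilon\to0$ gives $\varphi\leq At^{-\kappa}$. We claim that, after decreasing $\kappa$,
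\begin{equation}\label{eq:decay}
|\theta_t|^2\leq Ct^{-\kappa}\,,\qquad|F|^2+|L_\fa|^2\leq Ct^{-\kappa}r^{-2}\,.
\end{equation}
Only the bound on $L_\fa$ in the Ricci-flat case remains, since in the soliton case it follows from $|L|\leq C/t$. Integrating \eqref{eq:phi} against $w$ times a cut-off function gives $\int_t^{2t}|L_\fa|^2\leq Ct^{-1-\kappa}$. The function $|L_\fa|$ has Lipschitz constant at most $Ct^{-2}$ on this interval, so $t|L_\fa|\leq Ct^{-\kappa/3}$. \smallskip

\noindent{\it Step 2: Convergence of the fibers.}
The endomorphisms $\hat L\coloneqq\frac12\hat g_t^{-1}\hat g_t'$ and $\check L\coloneqq\frac12\check g_t^{-1}\check g_t'$ are the diagonal blocks of $L$ for the $g_t$-orthogonal splitting $\fa\oplus\fa^\perp$. By \eqref{eq:ode} and the formula for $\Pi'$ in Lemma \ref{lem:proj}, $w^{-1}(w\hat L)'$ and $w^{-1}(w\check L)'$ equal the corresponding blocks of $\Ric(g_t)$, up to terms of size $O(|L_\fa|^2)$. Hence \eqref{eq:oneill}, Theorem \ref{thm:sym} and \eqref{eq:decay} give
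\begin{equation}\label{eq:blocks}
\hat L'+\xi\hat L=O(t^{-\kappa}r^{-2})\,,\qquad\check L'+\xi\check L=\Ric(\check g_t^\sT)+O(t^{-\kappa}r^{-2})\,.
\end{equation}
Since $|\hat L|^2=\tr(\hat L^2)$, the first equation gives $(w|\hat L|)'\leq Cw\,t^{-\kappa}r^{-2}$ almost everywhere. By Lemma \ref{lem:w}, $|\hat L|\leq Ct^{-1-\kappa}$. This is integrable, so $\hat g_t$ converges to a positive definite limit $\hat g$. \smallskip

\noindent{\it Step 3: Convergence of the base.}
By Theorem \ref{thm:sym}, we may replace $\check g_t$ with $\check g_t^\sT$ in \eqref{eq:blocks}. By \eqref{eq:sizes}, $r^{-2}\check g_t^\sT$ stays in a compact set of invariant inner products on $\fm/\fa$.

In the soliton case, $\xi=1+O(t^{-1})$, and $\check L'=O(t^{-2})$ by Proposition \ref{prop:apriori}. So $\check L=\Ric(\check g_t^\sT)+O(t^{-1-\kappa})$. In terms of $s=\log t$, the curve $x=t^{-1}\check g_t^\sT$ satisfies
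$$
\dot x=2\Ric(x)-x+O(e^{-\kappa s})=-\grad\big(2\scal+\log\det\big)(x)+O(e^{-\kappa s})\,.
$$
By Lemma \ref{lem:loj}, $x$ converges to a metric $\check g$ with $\Ric(\check g)=\frac12\check g$, and $\dot x\to0$.

In the Ricci-flat case, write $\check g_t^\sT=\varrho^2x$ with $\det x=1$, so that $ct\leq\varrho\leq Ct$. Let $L^0$ and $\Ric^0$ denote the trace-free parts of $\check L$ and $\Ric$. We have $\xi=d\,\varrho'/\varrho+\tr\hat L$, and $\hat L'=O(t^{-2-\kappa})$ by Step 2. So the equation $\xi'=-|L|^2$ becomes
\begin{equation}\label{eq:rho}
d\,\varrho''/\varrho=-|L^0|^2+O(t^{-2-\kappa})\,.
\end{equation}
Thus $\varrho'$ is bounded and the positive part of $\varrho''$ is integrable. It follows that $\varrho'$ converges to $\lim\varrho/t>0$. Define $s$ by $\mathrm{d}s=\mathrm{d}t/\varrho$, so that $x^{-1}\dot x=2\varrho L^0$. The trace-free part of the second equation in \eqref{eq:blocks} reads
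$$
\nabla_s\dot x+(d-1)\varrho'\,\dot x=2\Ric^0(x)+O(e^{-\kappa s})=-\grad(2\scal)(x)+O(e^{-\kappa s})
$$
on the manifold of invariant inner products of determinant one. Since $d\geq2$, Lemma \ref{lem:loj} applies. It shows that $x$ converges to an Einstein metric and that $\dot x\to0$. So $t^{-2}\check g_t$ converges to an Einstein metric $\check g$, and $t\check L\to\mathrm{Id}$. By \eqref{eq:rho}, $t^2(\tr\check L)'\to-d$. The trace of the second equation in \eqref{eq:blocks} then gives $\scal(\check g)=d^2-d$. \smallskip

\noindent{\it Step 4: Higher derivatives.}
Steps 1--3 show that $|g-g_\infty|_{g_\infty}\to0$. By interpolation, it remains to bound $r^k|(D^{g_\infty})^k(g-g_\infty)|_{g_\infty}$ for each $k$. By Theorem \ref{thm:sym}, we may replace $g_t$ with $g_t^\sT$.

Consider the $g_\infty$-orthonormal frame formed by $\partial_t$, a fixed basis of $\fa$, and $r^{-1}$ times a fixed basis of $\fb$. By Proposition \ref{prop:apriori}, the $k$-th $t$-derivatives of the components of $g_t$ in this frame are $O(r^{-k})$. The connection coefficients of $g_\infty$ are $O(r^{-1})$, and their $k$-th $t$-derivatives are $O(r^{-1-k})$, with one exception: the derivative along $X\in\fa$ also contains the term $\ad(X)$. This term annihilates $\Ad(\sT)$-invariant tensors, and covariant derivatives of such tensors are again invariant. The bounds follow.
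\end{proof}

\begin{corollary}\label{cor:cone}
Let $(M,g)$ be as in Theorem \ref{thm:A}, let $d$ be the dimension of the local quotient, and let $o\in M$.
\begin{itemize}
\item[i)] In the Ricci-flat case, $d\geq2$ and $R^{-(d+1)}\mathrm{vol}\,B(o,R)$ has a positive finite limit as $R\to\infty$. The tangent cone at infinity is unique, and it is the metric cone over $\sG/\sH\sT$ with the metric induced by $\check g$.
\item[ii)] In the soliton case, $R^{-(1+d/2)}\mathrm{vol}\,B(o,R)$ has a positive finite limit, and $t\scal(g)\to d/2$.
\end{itemize}
\end{corollary}

\begin{proof}
The claims on the volume follow from Theorem \ref{thm:A}, since $t$ differs from the distance to $o$ by a bounded function.

In the Ricci-flat case, fix $\epsilon>0$ and rescale $g$ by $\lambda^{-2}$. As $\lambda\to\infty$, the region $\{\epsilon\lambda\leq t\leq\lambda/\epsilon\}$ is $(1+o(1))$-bi-Lipschitz to $[\epsilon,1/\epsilon]\times\sG/\sH$ with the metric $\mathrm{d}t^2+t^2\check g+\lambda^{-2}\hat g$. The projection to $[\epsilon,1/\epsilon]\times\sG/\sH\sT$ is a Riemannian submersion onto a cone metric that does not depend on $\lambda$. The diameter of its fibers tends to zero, because $\exp(\fa)$ is dense in $\sT$. The region $\{t\leq\epsilon\lambda\}$ has rescaled diameter at most $3\epsilon$ for large $\lambda$. Letting $\epsilon\to0$ proves i).

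In the soliton case, $\scal(g)=-f''-hf'$. We have $f'\to-1$ and $th\to d/2$. Also $f''=O(t^{-2})$, by $h'=f''-|L|^2$ and Proposition \ref{prop:apriori}. This proves ii).
\end{proof}

\appendix

\section{Curvature and diameter estimates}\label{app:est}

We use three known results. The first is the gap theorem of \cite{BLS19}: every homogeneous $m$-manifold satisfies $|\Rm|\leq C(m)|\Ric|$. The second is Shi's local estimate \cite{Shi89}: if a Ricci flow has $|\Rm|\leq\varrho^{-2}$ on a parabolic ball of radius $\varrho$, then $|D^k\Rm|\leq C_k\varrho^{-2-k}$ at its center. The third is Perelman's distance estimate \cite[Lemma 8.3]{Per02}: if $\Ric\leq C\varrho^{-2}$ on the $\varrho$-balls about two points, then their distance decreases at a rate of at most $C'/\varrho$ along the Ricci flow. We apply the last two to the Ricci flow generated by $\grad f$, which moves points with speed at most one.

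\begin{proof}[Proof of Proposition \ref{prop:apriori}]
We start with an observation. The function $u=\int(\det g_t)^{-1/2}\mathrm{d}t$ is harmonic, and $\partial_t=\grad u/|\grad u|$. By \eqref{eq:h}, $|\grad u|$ varies by a bounded factor on any ball of radius $\varrho\leq t/2$ centered at level $t$. Suppose that $|(D^g)^k\Rm|\leq C_k\varrho^{-2-k}$ on such a ball for all $k$. Pulling back by the exponential map and applying interior elliptic estimates to $u$, we obtain at the center
\begin{equation}\label{eq:harm}
|(D^g)^kL|\leq C_k\,\varrho^{-1-k}\,.
\end{equation}

\noindent{\it Step 1: The curvature.}
Let $\mathcal{R}(t)$ be the value of $|\Rm(g)|$ at level $t$. Set $\ell\coloneqq\mathcal{R}^{-1/2}$ in the Ricci-flat case and $\ell\coloneqq\mathcal{R}^{-1/2}+\mathcal{R}^{-1}$ in the soliton case. It suffices to show that $\ell\geq ct$ for $t\geq1$.

Suppose not. By point picking, there are $t_n\to\infty$ such that $\ell_n\coloneqq\ell(t_n)=o(t_n)$ and $\ell\geq\ell_n/2$ on $[t_n-\ell_n,t_n+\ell_n]$. On this interval $\mathcal{R}\leq4\mathcal{R}_n$, where $\mathcal{R}_n\coloneqq\mathcal{R}(t_n)$. By Shi's estimates and \eqref{eq:harm}, on $I_n\coloneqq[t_n-\ell_n/2,t_n+\ell_n/2]$ we have
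$$
|(D^g)^k\Rm|\leq C_k\mathcal{R}_n^{1+k/2}\,,\qquad|(D^g)^kL|\leq C_k\mathcal{R}_n^{(1+k)/2}\,.
$$
By \eqref{eq:h}, $\int_{I_n}|L|^2=O(1/t_n)=o(\mathcal{R}_n^{1/2})$. Together with the derivative bounds, this gives $|L|=o(\mathcal{R}_n^{1/2})$ on $I_n$. By interpolation, $|D^gL|=o(\mathcal{R}_n)$ at $t_n$.

We claim that also $|\Ric(g)|=o(\mathcal{R}_n)$ at $t_n$. This needs proof only in the soliton case. There $|\Ric(g)|=|\mathrm{Hess}_g(f)|\leq|L|+|f''|$. So $\int_{I_n}|\Ric(g)|\to0$, by \eqref{eq:h} and the Cauchy--Schwarz inequality. On a steady soliton, the derivative of $\Ric(g)$ along $\grad f$ equals the rough Laplacian of $\Ric(g)$ plus terms quadratic in the curvature. Since $f'\to-1$,
$$
|D^g_{\partial_t}\Ric(g)|\leq C\min\{\mathcal{R}_n^{3/2},\mathcal{R}_n^2\}\leq C\,\mathcal{R}_n/\ell_n\quad\text{on }I_n\,.
$$
As $\mathcal{R}_n\ell_n\geq1$, the claim follows.

The Gauss and Riccati equations now give $|\Ric(g_{t_n})|=o(\mathcal{R}_n)$. By the gap theorem, $|\Rm(g_{t_n})|=o(\mathcal{R}_n)$. The Gauss, Codazzi and Riccati equations then give $\mathcal{R}_n=o(\mathcal{R}_n)$, a contradiction. Hence $|\Rm(g)|\leq Cr^{-2}$, and Shi's estimates give $|(D^g)^k\Rm(g)|\leq C_kr^{-2-k}$. \smallskip

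\noindent{\it Step 2: The shape operator.}
In the Ricci-flat case, the bounds on $L$ and $L'$ follow from \eqref{eq:harm} with $\varrho=t/2$. In the soliton case, $\partial_t=-\grad f/|\grad f|$ and $\mathrm{Hess}_g(f)=-\Ric(g)$. So $|(D^g)^kL|\leq C_kr^{-2-k}=C_kt^{-1}r^{-k}$. Moreover, $L$ is the tangential part of $\Ric(g)/|f'|$. As in Step 1, $D^g_{\partial_t}\Ric(g)=O(t^{-2})$. Since $f''=O(t^{-1})$, we get $L'=O(t^{-2})$. \smallskip

\noindent{\it Step 3: The diameter.}
Since $|L|\leq C/t$, the projection of $[t/2,2t]\times\sG/\sH$ onto the orbit at level $t$ is uniformly Lipschitz. So it suffices, for large $t$, to join any two points of this orbit by a path of length at most $Cr$ inside that region.

In the Ricci-flat case, the orbit has diameter at most $2t+C$ in $M$. By the Bishop--Gromov inequality, it is covered by a bounded number of balls of radius $t/4$ centered on it. The orbit is connected, so a chain of these balls provides the path.

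In the soliton case, we move two points of an orbit outwards by the flow of $-\grad f$. This corresponds to running the Ricci flow backwards. By Perelman's estimate with $\varrho=\sqrt t$, their distance in $M$ grows at a rate of at most $C/\sqrt t$. Since $|f'|\geq c$ for $t\geq1$, the orbit at level $t$ has diameter at most $C\sqrt t$ in $M$. A minimizing geodesic between two of its points is then the required path.
\end{proof}

\section{Convergence of gradient-like systems}\label{app:loj}

The following lemma is a variant of results in \cite{HJ98,CJ03}. We include the short proof.

\begin{lemma}\label{lem:loj}
Let $U$ be an analytic function on an analytic Riemannian manifold. Let $x(s)$, $s\geq s_0$, be a curve of bounded speed in a compact set, with
$$
\beta\,\nabla_s\dot x+b(s)\,\dot x=-\grad U(x)+O(e^{-\kappa s})\,,
$$
where $\beta\in\{0,1\}$, $\kappa>0$ and $c\leq b(s)\leq C$. Then $\dot x\to0$, and $x$ converges to a critical point of $U$.
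\end{lemma}

\begin{proof}
Set
$$
N\coloneqq|\dot x|+|\grad U(x)|+e^{-\kappa s}\,,\qquad E\coloneqq U(x)+\beta\Big(\tfrac12|\dot x|^2+\mu\langle\grad U(x),\dot x\rangle\Big)+Ae^{-2\kappa s}\,.
$$
For $\mu>0$ small and $A$ large, the equation and Young's inequality give $\dot E\leq-cN^2$. So $E$ decreases to a limit $E_\infty$, and $N^2$ is integrable. The function $|\grad U(x)|$ is Lipschitz in $s$, so it tends to zero. The same holds for $|\dot x|$, by the same argument if $\beta=1$ and by the equation if $\beta=0$. Hence $U(x)\to E_\infty$.

The limit set of $x$ is a compact set of critical points on which $U=E_\infty$. By the {\L}ojasiewicz inequality, there is $\alpha\in(0,\frac12]$ such that $|U-E_\infty|^{1-\alpha}\leq C|\grad U|$ near this set. Thus $(E-E_\infty)^{1-\alpha}\leq CN$ for large $s$, and
$$
-\frac{\mathrm{d}}{\mathrm{d}s}(E-E_\infty)^\alpha\geq cN\geq c|\dot x|\,.
$$
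So the curve has finite length, and it converges.
\end{proof}

\end{document}
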